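\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\newtheorem*{exs}{Examples}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\NS}{\operatorname{NS}}

\title[Theta multiplicities and Xiao's bound]{Theta multiplicities, the Gauss--Manin connection and Xiao's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{Introduction}
\medskip

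This paper concerns Xiao's problem of bounding the fixed part of a moving family of Jacobians. We show that its dimension can exceed half the genus only by a multiple of the largest multiplicity of the theta divisor.

Throughout, $f:S\to B$ is a non-isotrivial fibration of a smooth complex projective surface over a smooth curve, with fibres of genus $g\ge2$. The dimension of the fixed part is the relative irregularity $q_f=q(S)-g(B)$. It is at most the rank $u_f$ of the flat unitary summand of $f_*\om_{S/B}$.

Xiao proved that $q_f\le(5g+1)/6$ in general \cite{X1}, and that $q_f\le (g+1)/2$ if $B=\mathbb P^1$ \cite{X2}. He conjectured the second bound for every base. Pirola \cite{P} and Albano and Pirola \cite{AP} found fibrations with $q_f=g/2+1$, and the \emph{modified Xiao conjecture} asserts that always $q_f\le g/2+1$. Cai \cite{Cai} treated hyperelliptic and bielliptic fibres. Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN} proved that $q_f\le g-c$, where $c$ is the Clifford index of the general fibre. This was extended to $u_f$ in \cite{GST} and improved for plane curves in \cite{FNP}. The bound $g-c$ has the conjectured leading term only if $c$ is nearly maximal.

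For a smooth curve $F$ of genus $g$ put
$$\nu(F)=\max\{h^0(L):\deg L=g-1\}.$$
By Riemann's theorem this is the largest multiplicity of a point on the theta divisor of $F$. Our main result has the leading term $g/2$ and needs no hypothesis on the fibres or on the base.

\begin{thm}\label{mainthm}
For every smooth fibre $F$ of $f$ one has
$$q_f\le u_f\le \frac g2+3\nu(F)-2.$$
\end{thm}

For instance, a general $d$-gonal curve has $\nu\le\sqrt g+g/d$ (see \cite{Pf}). If the general fibre of $f$ is such a curve with $d\approx\sqrt g$, the Clifford index gives a bound close to $g-\sqrt g$, while Theorem \ref{mainthm} gives $g/2+O(\sqrt g)$. The invariant $\nu$ is also controlled by hyperbolic geometry.

\begin{cor}\label{syscor}
If some smooth fibre of $f$ has no closed geodesic of length less than $\ell$, then
$$q_f\le u_f\le\Bigl(\frac12+\frac{3}{2\log\cosh(\ell/4)}\Bigr)g.$$
\end{cor}

The constant $1/2$ is optimal, since there are fibrations with $q_f\ge g/2$ and $\ell$ arbitrarily large. Moreover, for $u_f$ a correction term linear in $\nu$ is necessary, so Theorem \ref{mainthm} is sharp up to the coefficient $3$ (see section \ref{syssec}).

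The same method gives a bound in which the hypothesis is placed on the fixed part instead of the fibres.

\begin{thm}\label{picthm}
Let $S\to A$ be a morphism to an abelian variety of Picard number $\rho$, such that $H^1(A,\Q)\to H^1(F,\Q)$ is injective for a smooth fibre $F$. Assume that every Hodge substructure of $H^3(A,\Q)$ with $h^{3,0}=0$ is contained in $\NS(A)_\Q\cdot H^1(A,\Q)$. Then
$$\dim A\le\frac g2+6\sqrt{\rho g}.$$
\end{thm}

One can always find such a morphism with $A$ isogenous to the fixed part. The assumption on $H^3$ holds, for example, for products of very general abelian varieties or Jacobians. The idea that the Abel--Jacobi map of the fibres governs the failure of Xiao's inequality is due to Pirola \cite{P}. In Theorem \ref{picthm} this map is not required to be constant.

We do not prove the modified Xiao conjecture, nor its asymptotic form $q_f\le g/2+o(g)$ for all fibrations. The results above establish the asymptotic form when some fibre has $\nu=o(g)$, and when the fixed part is as in Theorem \ref{picthm} with $\rho=o(g)$.

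The proofs use a rational vector field lifting a vector field on $B$. Its polar divisor $D$ is a supporting divisor of the Kodaira--Spencer class in the sense of \cite{GA}, \cite{BGN}. Those papers obtain Xiao's bound from the Castelnuovo--de Franchis theorem when $D$ is rigid. Here $D$ is allowed to move. At a simple pole of the vector field the Gauss--Manin connection lowers orders of vanishing by exactly two, and this leaves little room for flat forms of even order. Odd orders account for at most half of all holomorphic forms, which explains the term $g/2$.

\section{Flat spaces of differentials}

In this section we recall how the Gauss--Manin connection is expressed on the generic fibre.

\subsection{Lifts and their poles}

Let $t\in\C(B)$ be a local coordinate at a point with smooth fibre. Let $k\supset\C(B)$ be the field of convergent Puiseux series in $t$. It is algebraically closed, and the constants of $d/dt$ are $\C$. We put $C=S\times_B\operatorname{Spec}k$, and denote by $\KK$ the function field of $C$ and by $K$ a canonical divisor. For a subspace $W\subset H^0(K)$ and an effective divisor $Z$ we write $W(-Z)=W\cap H^0(K-Z)$.

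\begin{defi}
A \emph{lift} is a derivation $X$ of $\KK$ extending $d/dt$. Its \emph{polar divisor} is $D=\sum\mu_p\,p$, where $\mu_p\ge0$ is the least integer such that $X(\OO_p)\subset\mathfrak m_p^{-\mu_p}$.
\end{defi}

Let $x$ be a uniformizer at $p$, and let $X_0$ be the lift that differentiates the coefficients of expansions in $k((x))$. Then $X=X_0+X(x)\partial_x$, so $\mu_p$ is the order of the pole of $X(x)$. A lift acts on $\Omega^1_{\KK/k}$ by $L_X(b\,dx)=X(b)\,dx+b\,dX(x)$, that is,
\begin{equation}\label{lie}
L_X(b\,dx)=X_0(b)\,dx+d\bigl(b\,X(x)\bigr).
\end{equation}
Modulo exact forms this operator does not depend on $X$.

Let $E$ be the pull-back of $\Omega^1_S$ to $C$. There is an exact sequence
$$0\to\OO_C\,dt\to E\to\OO_C(K)\to0.$$

\begin{lem}\label{liftlem}
(a) Every line subbundle $M\subset E$ other than $\OO_C\,dt$ maps isomorphically onto $\OO_C(K-D)$, where $D$ is the polar divisor of some lift.

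\noindent
(b) If $g\ge3$ then there is a lift with $\deg D\le 3g/2-1$.
\end{lem}

\begin{proof}
(a) Lifts are the rational sections of $E^\vee$ taking the value $1$ on $dt$. Exactly one of them annihilates $M$. For this lift $X$, the bundle $M$ is generated at $p$ by $x^{\mu_p}(dx-X(x)\,dt)$, whose image is $x^{\mu_p}dx$.

\noindent
(b) By Nagata's theorem \cite{N}, every bundle $E$ of rank two on a curve of genus $g$ has a line subbundle $M$ with $\deg E-2\deg M\le g$. Here $\deg M\ge g/2-1>0$, so (a) applies to $M$.
\end{proof}

\subsection{Flat spaces}\label{flatsec}

Fix a lift $X$ with polar divisor $D$.

\begin{defi}
A $k$-subspace $V\subset H^0(K)$ is \emph{flat} if $L_XV\subset V+d\KK$. Its \emph{defect} with respect to $X$ is $r=\dim V/V(-D)$.
\end{defi}

A nonzero regular form is not exact. Hence for a flat space $V$ and $\om\in V$ there is a unique decomposition
\begin{equation}\label{decomp}
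L_X\om=\nabla\om+dh_\om,\qquad \nabla\om\in V,\quad h_\om\in\KK/k.
\end{equation}
We have $\nabla(\lambda\om)=\lambda'\om+\lambda\nabla\om$ for $\lambda\in k$, and $\om\mapsto h_\om$ is $k$-linear. We call $\om$ \emph{horizontal} if $\nabla\om=0$.

\begin{ex}
Let $\om$ be a local holomorphic section of $f_*\om_{S/B}$ with constant cohomology class, and let $X$ be a lift defined over $\C(B)$. The periods of $L_X\om$ on a general fibre are the derivatives of those of $\om$, so they vanish. Exactness of a form with bounded poles is a linear condition, so $L_X\om\in d\KK$. Thus the flat unitary summand gives a flat space of dimension $u_f$ with a horizontal basis. Likewise, the restrictions of any set of holomorphic $1$-forms on $S$ are horizontal and span a flat space.
\end{ex}

Let $H\subset\KK$ be the space of all representatives of the classes $h_\om$, $\om\in V$. It contains $k$.

\begin{lem}\label{Hlem}
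One has $H\subset H^0(D)$ and $\dim H=r+1$. The function $h_\om$ is constant if and only if $\om\in V(-D)$.
\end{lem}

\begin{proof}
Write $\om=b\,dx$ near $p$. By \eqref{lie} and \eqref{decomp}, the function $h_\om-bX(x)$ is regular at $p$. All the assertions follow.
\end{proof}

\subsection{The case of zero defect}

The next lemma is a form of the Castelnuovo--de Franchis argument used in \cite{BGN}, \cite{GST}.

\begin{lem}\label{cdflem}
If $V$ has a horizontal basis and $r=0$, then $\dim V\le(g+1)/2$.
\end{lem}

\begin{proof}
We may assume that $\dim V\ge2$. Let $(\om_i)$ be a horizontal basis. By Lemma \ref{Hlem} we have $L_X\om_i=0$. Therefore $X$ kills $\varphi=\om_1/\om_2\notin k$. Since $L_Xd\varphi=dX(\varphi)=0$, it also kills the functions $\psi_i=\om_i/d\varphi$.

Let $Z$ be the smooth projective curve with function field $k(\varphi,\psi_1,\psi_2,\ldots)$. The forms $\om_i=\psi_i\,d\varphi$ come from $Z$, and they are regular there because their pull-backs are. Hence $\dim V\le g(Z)$.

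The constants of $X$ are linearly disjoint from $k$ over $\C$, so $Z$ is defined over $\C$. As $f$ is not isotrivial, the map $C\to Z$ has degree at least two. The Hurwitz formula gives $g(Z)\le(g+1)/2$.
\end{proof}

\section{Orders of vanishing along the polar divisor}

In this section $X$ is a lift with polar divisor $D$, and $V$ is a flat space of defect $r$.

\subsection{A filtration}

For a nonempty subset $\Si$ of the support of $D$ we set
$$D_\Si=\sum_{p\in\Si}\mu_p\,p,\qquad P=\sum_{p\in\Si}p,\qquad G=D_\Si+P.$$
Every subspace $W\subset H^0(K)$ has the finite filtration
\begin{equation}\label{filt}
W\supset W(-D_\Si)\supset W(-G)\supset W(-G-D_\Si)\supset W(-2G)\supset\ldots
\end{equation}
We denote every second quotient by
$$\gr_iW=W(-iG)/W(-iG-D_\Si),\qquad i\ge0,$$
and put $s_i=\dim\gr_iV$.

\begin{lem}\label{evenlem}
One has $s_i\le r$ for all $i\ge0$.
\end{lem}

\begin{proof}
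Put $V^\circ=V(-D)$ and $\epsilon_i=s_i-\dim\gr_iV^\circ$. Each quotient of the filtration \eqref{filt} of $V^\circ$ embeds into the corresponding quotient for $V$. Hence $\epsilon_i\ge0$ and $\sum\epsilon_i\le r$. Also $\gr_0V^\circ=0$, so $s_0=\epsilon_0$.

Let $\om$ be a nonzero element of $V^\circ(-(i+1)G)$. Then $\nabla\om=L_X\om$ by Lemma \ref{Hlem}. At a point $p\in\Si$ write $\om=b\,dx$, where $j=\ord_pb\ge\mu_p+1$. The first term in \eqref{lie} has order at least $j$, and the second has order exactly $j-\mu_p-1$. Thus
$$\ord_p\nabla\om=\ord_p\om-(\mu_p+1)\qquad\text{for all }p\in\Si.$$
It follows that $\nabla$ induces an injection $\gr_{i+1}V^\circ\to\gr_iV$. This injection is $k$-linear, because the term $\lambda'\om$ in the Leibniz rule lies in $V(-iG-D_\Si)$. Therefore $s_{i+1}\le s_i+\epsilon_{i+1}$, and by induction $s_i\le\epsilon_0+\ldots+\epsilon_i\le r$.
\end{proof}

The remaining quotients of \eqref{filt} can be bounded without using flatness.

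\begin{lem}\label{oddlem}
Suppose that $\varphi\in\KK$ has a pole of order between $1$ and $\mu_p$ at every $p\in\Si$. Let $Z$ be the part of the polar divisor of $\varphi$ supported outside $\Si$. Then
$$\dim V\le\frac{g+\deg Z}2+\sum_{i\ge0}s_i.$$
\end{lem}

\begin{proof}
Let $D'+Z$ be the polar divisor of $\varphi$, so that $P\le D'\le D_\Si$. Put $A_i=iG+D_\Si$ and $o_i=\dim V(-A_i)/V(-A_i-P)$. Then $\dim V=\sum(s_i+o_i)$.

For a divisor $N$ write $l(N)=h^0(K+Z-N)$. The inclusion $V\subset H^0(K+Z)$ gives
$$o_i\le l(A_i)-l((i+1)G).$$
Multiplication by $\varphi$ embeds $V(-A_i)/V(-A_i-P)$ into
$$H^0(K+Z-A_i+D')/H^0(K+Z-A_i+D'-P).$$
Since $iG\le A_i-D'$ and $A_i-D'+P\le A_i$, we also get
$$o_i\le l(iG)-l(A_i).$$
Adding the two inequalities and summing over $i$, we obtain $2\sum o_i\le l(0)\le g+\deg Z$.
\end{proof}

Assume now that $r\ge1$. Let $h$ be a general element of $H$, and take for $\Si$ the set of its poles. Then $H\subset H^0(D_\Si)$, and Lemma \ref{oddlem} with $\varphi=h$ gives
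\begin{equation}\label{basic}
\dim V\le\frac g2+\sum_{i\ge0}s_i.
\end{equation}
We estimate the last sum in two ways.

\subsection{The estimate by the theta multiplicity}

Put $\nu=\nu(C)$. By adding points one sees that $h^0(L)\le\nu$ whenever $\deg L\le g-1$.

\begin{prop}\label{nuprop}
If $r\ge1$ and $\deg D\le g-1$, then $\dim V\le g/2+3\nu-2$.
\end{prop}

\begin{proof}
Take $\Si$ as in \eqref{basic}, and let $a\ge0$ be the largest integer with $a\deg G\le g-1$. The divisor $K-(a+1)G$ has degree less than $g-1$, so
$$\sum_{i>a}s_i\le h^0(K-(a+1)G)\le\nu.$$
Next, $r+1\le h^0(D_\Si)\le\nu$. Since the dimension of a complete linear system of effective divisors is superadditive, we also have $ar+1\le h^0(aD_\Si)\le\nu$. Lemma \ref{evenlem} now gives
$$\sum_{i\le a}s_i\le(a+1)r\le2\nu-2.$$
It remains to apply \eqref{basic}.
\end{proof}

\subsection{The estimate by the defect}

We will use two classical inequalities of Castelnuovo. The first is a weak form of his genus bound (see \cite{ACGH}, III.2): a nondegenerate integral curve of degree $e$ in $\mathbb P^r$ has $e\ge r$ and geometric genus at most $e^2/r$. The second (see \cite{St}, 3.11) concerns a function field generated by two subfields of indices $n_1,n_2$ and genera $g_1,g_2$. Its genus is at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.

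\begin{prop}\label{rprop}
If $r\ge1$, then $\dim V\le g/2+6\sqrt{rg}$.
\end{prop}

\begin{proof}
Put $\delta=\dim V-g/2$. Let $h\in H$ be general, let $\Si_1$ be the set of its poles, and let $\Si_2$ be the set of poles of $X(h)$ outside $\Si_1$. Put
$$G_j=\sum_{p\in\Si_j}(\mu_p+1)\,p,\qquad d_j=\deg G_j\qquad(j=1,2).$$
The pole of $X(h)$ at $p$ has order at most $2\mu_p+1$ if $p\in\Si_1$, and at most $\mu_p$ otherwise. In particular, $\Si_2$ lies in the support of $D$, and $X(h)$ has degree at most $2d_1+d_2$.

We have $H^0(K-iG_j)=0$ for $id_j>2g-2$. Hence Lemma \ref{evenlem} and \eqref{basic} give
\begin{equation}\label{est1}
\delta\le r+2rg/d_1.
\end{equation}
If $d_2>0$, we can also apply Lemmas \ref{evenlem} and \ref{oddlem} to $\Si=\Si_2$ and $\varphi=X(h)$. Here $\deg Z\le2d_1$, so
\begin{equation}\label{est2}
\delta\le d_1+r+2rg/d_2.
\end{equation}
We claim that in addition
\begin{equation}\label{est3}
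\delta\le r+6d_1+2d_2.
\end{equation}

Let $\pi:C\to Y$ be the map of smooth curves defined by the subfield $k(H,X(h))\subset\KK$, and let $m=\deg\pi$. The field $k(Y)$ is finite over $k(h)$, and $X$ maps $k(h)$ into $k(Y)$. Differentiating minimal polynomials, we see that $X$ preserves $k(Y)$. Consequently the trace $\tr$ from forms on $C$ to forms on $Y$ commutes with $L_X$.

Let $V'$ be the kernel of $\tr$ on $V$. For $\om\in V'$ the trace of \eqref{decomp} reads
$$0=\tr\nabla\om+m\,dh_\om,$$
because $h_\om\in k(Y)$. The first term is regular and the second is exact, so both vanish. Thus $V'$ is flat of defect zero. By Lemma \ref{evenlem}, applied with $\Si=\Si_1$, we have $\gr_iV'=0$ for all $i$.

Next, $G_1=\pi^*G_Y$ for a divisor $G_Y$ on $Y$. Indeed, $\Si_1$ is a union of fibres of $\pi$, since $h\in k(Y)$. If $p\in\Si_1$ and $z$ is a uniformizer at $\pi(p)$, then the function $X(z)/z\in k(Y)$ has a pole of order exactly $\mu_p+1$ at $p$. It follows that $\tr$ maps $V(-iG_1)$ to $H^0(K_Y-iG_Y)$. So for $id_1/m>2g(Y)-2$ we have $V(-iG_1)\subset V'$, and therefore $s_i=0$. Now \eqref{basic} gives
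\begin{equation}\label{estY}
\delta\le r+2r\,m\,g(Y)/d_1.
\end{equation}

To bound $g(Y)$, let $g_0$ be the genus of $k(H)$ and let $n=[\KK:k(H)]$. The space $H$ maps $C$ onto a nondegenerate curve of degree at most $d_1/n$ in $\mathbb P^r$. Hence $n\le d_1/r$ and $ng_0\le d_1^2/r$. The second inequality of Castelnuovo, applied to the subfields $k(H)$ and $k(X(h))$ of $k(Y)$, gives
$$m\,g(Y)\le ng_0+n(2d_1+d_2)\le\frac{d_1}{r}(3d_1+d_2).$$
This also holds when $X(h)\in k$, since then $k(Y)=k(H)$. Together with \eqref{estY} it proves \eqref{est3}.

Finally, put $T=\sqrt{rg}$ and note that $r\le T$. If $d_1\ge T/2$, then \eqref{est1} gives $\delta\le5T$. If $d_1<T/2\le d_2$, then \eqref{est2} gives $\delta\le 11T/2$. If both $d_1$ and $d_2$ are less than $T/2$, then \eqref{est3} gives $\delta\le5T$.
\end{proof}

\section{Applications}

\subsection{Theta multiplicities}

\begin{proof}[Proof of Theorem \ref{mainthm}]
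For $g=2$ the right-hand side is at least $g$, so assume that $g\ge3$. The relative Picard scheme of degree $g-1$ is proper over the smooth locus of $f$, and $h^0$ is upper semicontinuous on it. Hence $1\le\nu\le\nu(F)$, where $\nu=\nu(C)$.

Let $V$ be the flat space of dimension $u_f$ from section \ref{flatsec}. By Lemma \ref{liftlem}(b) we can choose a lift with $\deg D\le3g/2-1$.

If $\deg D\le g-1$, the required inequality follows from Lemma \ref{cdflem} when $r=0$, and from Proposition \ref{nuprop} when $r\ge1$.

If $\deg D\ge g$, then $h^0(K-D)\le\nu$. Lemma \ref{Hlem} and the Riemann--Roch theorem give
\begin{align*}
\dim V=r+\dim V(-D)&\le h^0(D)-1+h^0(K-D)\\
&=\deg D-g+2h^0(K-D)\le g/2-1+2\nu.
\end{align*}
This is at most $g/2+3\nu-2$.
\end{proof}

\subsection{Systoles and sharpness}\label{syssec}

The corollary follows from the standard mean value estimate for the Bergman kernel.

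\begin{proof}[Proof of Corollary \ref{syscor}]
Give the fibre $F$ its metric of curvature $-1$, so that its area is $4\pi(g-1)$. A line bundle $L$ of degree $g-1$ is the tensor product of a theta characteristic and a unitary flat line bundle, and thus it carries a hermitian metric.

Uniformize $F$ by the unit disc, with $0$ mapping to a given point $p$. A section $s$ of $L$ becomes a holomorphic function $\sigma$ with $|s|^2=|\sigma(z)|^2(1-|z|^2)$. The disc $|z|<\tanh(\ell/4)$ embeds into $F$, so
$$\|s\|^2\ge\int_{|z|<\tanh(\ell/4)}\frac{4|\sigma|^2\,dx\,dy}{1-|z|^2}\ge8\pi\log\cosh(\ell/4)\,|s(p)|^2.$$
For an orthonormal basis $(e_j)$ of $H^0(L)$, the sum $\sum|e_j(p)|^2$ is the maximum of $|s(p)|^2$ over sections of norm one. Integrating over $p$, we get
$$h^0(L)\le\frac{g-1}{2\log\cosh(\ell/4)}.$$
Now apply Theorem \ref{mainthm}.
\end{proof}

\begin{exs}
1. Let $Z$ be a curve of genus $\gamma\ge2$. Consider its double covers branched at a fixed point $p$ and a moving point $p'$. They form a fibration of genus $g=2\gamma$ with $q_f\ge g/2$. It is not isotrivial, because a curve has only finitely many maps onto $Z$.

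Let $\ell$ be the length of the shortest closed geodesic on $Z$. It can be made arbitrarily large by passing to unramified covers. Choose $p'$ at distance at least $\ell/2$ from $p$, and let $F$ be the corresponding fibre. By the Schwarz lemma, a loop of length less than $\ell/2$ on $F$ projects into an embedded open disc of radius $\ell/4$. This disc contains at most one branch point, so its preimage is a union of discs and the loop is contractible. Thus the constant $1/2$ in Corollary \ref{syscor} and in Theorem \ref{mainthm} cannot be lowered.

\smallskip\noindent
2. Consider the curves $y^n=x(x-1)(x-t)$ with $n\ge4$ prime to $3$, of the kind studied by Catanese and Dettweiler \cite{CD}. They have genus $g=n-1$. For $2n/3<j<n$ the forms $dx/y^j$ and $x\,dx/y^j$ are holomorphic, and they span a full eigenspace of the cyclic group acting on $H^1$. Hence $u_f\ge2\lfloor n/3\rfloor$. Since $\nu\le(g+1)/2$ by Clifford's theorem, an inequality $u_f\le g/2+a\nu+O(1)$ can hold only if $a\ge1/3$.
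\end{exs}

\subsection{Fixed parts of small Picard number}

\begin{proof}[Proof of Theorem \ref{picthm}]
Put $q=\dim A$, $\Lambda=H^1(A,\Q)$ and $U=H^{1,0}(A)$. We regard elements of $U$ as forms on $S$. We may assume that $\rho<q$, since otherwise $q\le\min(\rho,g)\le\sqrt{\rho g}$.

Pull-back to $S$ followed by $f_*$ is a morphism of Hodge structures
$$c:\textstyle\bigwedge^3\Lambda=H^3(A,\Q)\to H^1(B,\Q)(-1).$$
A polarization identifies $\Lambda^\vee$ with $\Lambda(1)$. The image of the transpose of $c$ then corresponds to a Hodge substructure of $H^3(A,\Q)$ with $h^{3,0}=0$. Let $\theta_1,\ldots,\theta_\rho$ be a basis of the Hodge classes in $\bigwedge^2\Lambda^\vee$. By our assumption, each coordinate of $c$ has the form $\sum_i\theta_i\wedge\beta_i$ with $\beta_i\in\Lambda_\C^\vee$. So, if $(\eta_j)$ is a basis of $H^0(B,\om_B)$, there are $\beta_{ij}\in\Lambda_\C^\vee$ such that
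\begin{equation}\label{push}
f_*(v\wedge w\wedge\bar u)=\sum_{i,j}(\theta_i\wedge\beta_{ij})(v,w,\bar u)\,\eta_j\qquad(u,v,w\in U).
\end{equation}
This is an equality of forms, not just of classes: the left-hand side is a closed current of type $(1,0)$, hence a holomorphic form.

Put $\beta_i=\sum_j(\eta_j/dt)\beta_{ij}$, and let $U_0\subset U\otimes\C(B)$ be the common kernel of $\beta_1,\ldots,\beta_\rho$. Then $\dim U_0\ge q-\rho>0$. The elements of $U_0$ are sections of $E$, and they generate a subsheaf of rank one or two.

Suppose first that the rank is one, and let $M$ be the saturation of this subsheaf. Since $U\otimes k$ embeds into $H^0(K)$, we have $M\ne\OO_C\,dt$. Take the lift associated with $M$ by Lemma \ref{liftlem}(a). The flat space $V=U\otimes k$ has a horizontal basis, and $U_0\subset V(-D)$. So its defect is at most $\rho$, and the theorem follows from Lemma \ref{cdflem} and Proposition \ref{rprop}.

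Suppose now that the rank is two. Specialize to a general point $b\in B$ with fibre $F$. We obtain a subspace $U_b\subset U$ of dimension at least $q-\rho$, which generates a subsheaf $E_b\subset\Omega^1_S|_F$ of rank two. For $v,w\in U$ define $[v,w]\in H^0(F,\om_F)$ by the equation $v\wedge w=dt\wedge[v,w]$ along $F$.

The forms $\theta_i$ vanish on $U\times U$, and the functionals $\beta_i(b)$ vanish on $U_b$. Evaluating \eqref{push} at $b$, we find that
$$\int_F[v,w]\wedge\bar u=0\qquad\text{for all }v,w\in U_b,\ u\in U.$$
Thus the forms $[v,w]$ lie in the orthogonal complement of $U$ in $H^0(F,\om_F)$, which has dimension $g-q$.

Since $U_b$ generates the rank two bundle $E_b$ on a curve, a general $v\in U_b$ vanishes nowhere as a section of $E_b$. For such $v$ the kernel of $w\mapsto[v,w]$ on $U_b$ is $\C v$. Therefore $q-\rho-1\le g-q$, and since $1\le\rho<g$ we get
$$q\le\frac{g+\rho+1}{2}\le\frac g2+\sqrt{\rho g}.\qedhere$$
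\end{proof}

\begin{rem}
The assumption on $H^3(A,\Q)$ holds if the complexified Hodge group of $A$ is a product of symplectic groups and $H^1(A,\C)$ is a sum of their standard representations. Indeed, by Weyl's decomposition of tensor spaces, $\NS(A)\cdot H^1(A,\C)$ has a complement in $H^3(A,\C)$ consisting of traceless tensors. Every irreducible constituent of this complement has a highest weight vector of type $(3,0)$. In particular, Example 1 with $Z$ very general and $A=J(Z)$ shows that the leading term in Theorem \ref{picthm} is optimal.
\end{rem}

\end{document}
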